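\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Non-perturbative localization on $\Z^d$]{Non-perturbative localization for multi-frequency quasi-periodic operators on $\mathbb{Z}^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider analytic $k$-frequency quasi-periodic operators on $\Z^d$, with $k$, $d$ and the \emph{coupling} arbitrary. For almost every frequency and at every energy, the averaged Christoffel function either stays above a fixed negative power of the scale or decays stretched exponentially. The energies of the second kind form an open set, on which Anderson localization holds. For Schr\"odinger operators with $d=1$ this set is the region of positive Lyapunov exponents. Duality gives a second open set, on which the spectrum is purely absolutely continuous for every phase.
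\end{abstract}

\maketitle

\section{Introduction and main results}

In one space dimension, localization for analytic quasi-periodic operators is governed by a single number. Following Jitomirskaya's work on the almost Mathieu operator \cite{j}, Bourgain and Goldstein \cite{bg} proved that a positive Lyapunov exponent implies Anderson localization for almost every frequency, whatever the size of the coupling. For one frequency there is now an arithmetic version \cite{gj}, and Avila's global theory \cite{avila} sorts the spectrum into supercritical, subcritical and critical energies.

On $\Z^d$ with $d\ge 2$ there are no transfer matrices, and the results for general analytic potentials are perturbative. Localization at large coupling was proved for one frequency in \cite{cd,csz}, for $k=d=2$ by Bourgain, Goldstein and Schlag \cite{bgs}, for $k=d$ by Bourgain \cite{gafa}, and for all $k,d$ by Jitomirskaya, Liu and Shi \cite{jls}. Each of these proofs starts from a diagonal operator. In general the threshold for the coupling cannot be made independent of the frequency \cite{bbook}. What may survive of the one-dimensional theory is therefore an intrinsic criterion, valid at any coupling, that takes the place of positivity of the Lyapunov exponent. For random potentials such criteria exist \cite{asfh,gk}, but they rest on independence and on an a priori Wegner estimate, and neither is available here. In this paper we prove a criterion of this kind for arbitrary $k$ and $d$.

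Let $S$ be a self-adjoint Toeplitz operator on $\ell^2(\Z^d)$ such that, for some $0<\rho\le1$,
\begin{equation}\label{hop}
|S(n,n')|\le \rho^{-1}e^{-\rho|n-n'|},
\end{equation}
where $|\cdot|$ is the maximum norm. The main example is the nearest neighbor Laplacian $\Delta$. Let $f$ be real analytic on $\T^k$. We study
\begin{equation}\label{op}
H(x)=S+\lambda f(x+nA)\delta_{nn'},\qquad n,n'\in\Z^d,
\end{equation}
with phase $x\in\T^k$, frequency matrix $A\in\T^{d\times k}$ and coupling $\lambda\in\R$. No non-degeneracy is assumed.

Let $\Lambda_N=[-N,N]^d\cap\Z^d$ and let $\Pi_N$ be the restriction to $\Lambda_N$. Put
\begin{equation}\label{kappa}
\kappa_N(x,E)=\sup_{0\ne\psi\in\ell^2}\frac{|\psi(0)|^2}{\|\psi\|^2+e^{2N}\|\Pi_N(H(x)-E)\psi\|^2},\qquad
\kappa_N(E)=\int_{\T^k}\kappa_N(x,E)\,dx .
\end{equation}
This is a Christoffel function. It is small when every approximate solution of $H\psi=E\psi$ in $\Lambda_N$ grows away from the origin. For $S=\Delta$ one may use exact solutions instead (Section \ref{sgreen}).

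We call $E$ \emph{insulating} if $\kappa_N(E)=O(N^{-p})$ for every $p$, and write $\cI_\lambda=\cI_\lambda(A)$ for the set of insulating energies. Our main result says that one polynomial bound at one scale is enough.

\begin{thm}\label{main}
There are $P,\sigma>0$, depending only on $d$ and $k$, with the following property. Given $S$ and $f$, for almost every $A$ there is $N_0$ such that for \emph{every} $(\lambda,E)\in\R^2$ exactly one of the following holds:
\begin{enumerate}
\item[(I)] $\kappa_N(E)\le e^{-N^\sigma}$ for all sufficiently large $N$;
\item[(II)] $\kappa_N(E)> N^{-P}$ for every $N\ge\max(N_0,|\lambda|,|E|)$.
\end{enumerate}
The set of $(\lambda,E)$ satisfying {\rm (I)} is open.
\end{thm}

Anderson localization in a set of energies means that the spectrum there is pure point with exponentially decaying eigenfunctions. Let $\mu_x$ be the spectral measure of $\delta_0$ for $H(x)$, and let $\cN=\int\mu_x\,dx$ be the density of states measure.

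\begin{thm}\label{loc}
Fix $S$, $f$ and $\lambda$.
\begin{enumerate}
\item[(a)] For every $x$, for almost every $A$, $H(x)$ has Anderson localization in $\cI_\lambda$.
\item[(b)] For almost every $A$ and every compact interval $I\subset\cI_\lambda$, the measure $\cN$ is absolutely continuous on $I$, and for some $C,\sigma'>0$
\begin{gather}
\int_{\T^k}\sup_{|\varphi|\le1}\big|\langle\delta_n,(\varphi 1_I)(H(x))\delta_0\rangle\big|\,dx\le Ce^{-|n|^{\sigma'}},\qquad n\in\Z^d,\label{dl}\\
\cN([E-\eta,E+\eta])=O(|\log\eta|^{-p})\quad\text{as }\eta\to0,\text{ for all }p\text{ and all }E\in I.\label{mod}
\end{gather}
\item[(c)] Conversely, if \eqref{dl} and \eqref{mod} hold on an interval $I$, then every interior point of $I$ is insulating.
\end{enumerate}
\end{thm}

Let $s(\theta)=\sum_nS(0,n)e^{2\pi in\cdot\theta}$ and $\hat S(m,m')=\hat f(m-m')$. For $\lambda>0$ the Aubry dual of \eqref{op} is
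\begin{equation}\label{dual}
\hat H(\theta)=\hat S+\lambda^{-1}s(\theta+Am)\delta_{mm'},\qquad m,m'\in\Z^k,\quad\theta\in\T^d,
\end{equation}
which is again of the form \eqref{op}. We call $E$ \emph{metallic} if $E/\lambda$ is insulating for $\hat H$, and \emph{critical} if it is neither insulating nor metallic.

\begin{thm}\label{tri}
\begin{enumerate}
\item[(a)] Fix $\lambda>0$. For almost every $A$ and \emph{every} $x$, the spectrum of $H(x)$ in the set of metallic energies is purely absolutely continuous.
\item[(b)] For almost every $A$, the insulating pairs and the metallic pairs $(\lambda,E)$, $\lambda>0$, form two open sets with no point of the spectrum in common. At a critical pair, {\rm (II)} holds for both $H$ and $\hat H$. If $f$ and $s$ are nonconstant, critical pairs exist.
\end{enumerate}
\end{thm}

Slow transport forces the insulating alternative at nearly all energies. Let $|X|$ be multiplication by $|n|$.

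\begin{thm}\label{trans}
Let $A$ be as in Theorem \ref{main}. Let $I$ be a compact interval, and let $\chi\in C_c^\infty(\R)$ equal $1$ near $I$. Suppose that for some $\beta\ge0$ and every $p\ge1$
\begin{equation}\label{slow}
\Big(\int_{\T^k}\big\||X|^pe^{-itH(x)}\chi(H(x))\delta_0\big\|^2dx\Big)^{1/2}\le C_p(1+|t|)^{\beta p}.
\end{equation}
Then the compact set $I\setminus\cI_\lambda$ has upper box dimension at most $P\beta$.
\end{thm}

The last two theorems verify the criterion in concrete regimes.

\begin{thm}\label{ex}
\begin{enumerate}
\item[(a)] Let $d=1$ and $S=\Delta$. For almost every $A$, an energy is insulating if and only if its Lyapunov exponent is positive.
\item[(b)] Given $S,f,\lambda$, a compact interval $I$ and $\delta>0$, there is $\varepsilon>0$ with the following property. If $S'$ satisfies \eqref{hop} and $\|S'-S\|\le\varepsilon$, then the set of $A$ for which $I$ is insulating for $S$ but not for $S'$ has measure at most $\delta$.
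\end{enumerate}
\end{thm}

For an integer $M$, let $f^{(M)}$ be the centered stationary Gaussian field on $\T^k$ with variance $1$ and covariance proportional to $\sum_{m\in\Z^k}e^{-M^2|y+m|_2^2}$. It is almost surely analytic and has correlation length $1/M$.

\begin{thm}\label{and}
Let $\lambda>0$, let $I$ be a nondegenerate closed interval, possibly unbounded, and let $V(n)$ be independent standard Gaussian variables. Suppose that the Anderson model satisfies, for some $0<\alpha<1$ and $C,c>0$,
\begin{equation}\label{fm}
\mathbb{E}\,\big|(\Pi_N(\Delta+\lambda V-E)\Pi_N)^{-1}(0,n)\big|^\alpha\le Ce^{-cN}\qquad(E\in I,\ |n|=N\ge1).
\end{equation}
Take $S=\Delta$, $f=f^{(M)}$, and $A$ uniformly distributed and independent of $f$. Then, for any $k\ge 1$, the probability that $I\subset\cI_\lambda$ tends to $1$ as $M\to\infty$.
\end{thm}

{\bf Remarks}
\begin{enumerate}
\item By Theorem \ref{ex}(a), Theorem \ref{loc}(a) extends the theorem of \cite{bg} to every dimension. By Theorem \ref{ex}(b) with $S=0$, it contains the large coupling theorem of \cite{jls} for the family \eqref{op}. In the same way Theorem \ref{tri}(a) gives purely absolutely continuous spectrum at small coupling. That application was announced in \cite{jls}; see \cite{bj,kr,kps} for related results.
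\item Two regimes far from the diagonal limit are covered. First, weakly coupled $k$-frequency chains on $\Z^d$ are localized, for most frequencies, on any compact interval where the Lyapunov exponent of a single chain is positive (Section \ref{sex}). Second, by Theorem \ref{and}, typical rapidly varying analytic potentials are localized wherever the Anderson model satisfies \eqref{fm}. By \cite{am} this includes all energies above a coupling threshold depending only on $d$, and large $|E|$ at every coupling. Gaussian ensembles at large coupling were treated in \cite{cs}.
\item Theorem \ref{main} is a quasi-periodic counterpart of the principle that fast power decay implies exponential decay \cite{asfh}; Proposition \ref{green} restates it for Green's functions. Theorem \ref{trans} is a counterpart of \cite{gk}. For earlier results on absolute continuity of $\cN$ see \cite{wxyz,gj}.
\item The sets of frequencies depend on $S$ and $f$ and are not arithmetic. Constrained matrices $A$, such as the diagonal ones of \cite{bgs,gafa}, are not treated. The exponent $P$ is surely far from optimal. For $d\ge2$ we do not know whether exponential decay of $\kappa_N(x,E)$ for almost every $x$, with no bound on the average, implies (I).
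\end{enumerate}

The proof keeps two ideas of \cite{bgs,gafa,jls}. Frequencies are removed so that every phase is surrounded by a wide annulus without resonances, and the core of the annulus is controlled by Cartan's lemma. In those papers and in \cite{liu}, Cartan's lemma is applied in balls of exponentially small radius, since larger perturbations could destroy the Green's function bounds. Each ball must contain a good phase. The induction therefore needs stretched exponential measure estimates at two scales before it can start.

We remove this requirement. The relevant functions are rational in the phase, of polynomial degree. Outside a set of polynomially small measure they are therefore stable in complex balls of \emph{polynomial} radius, however large they are (Lemma \ref{stab}). We also replace Green's functions of finite regions by approximate solutions of $(H-E)g=\delta_0$ on the whole lattice. No boundaries appear, so no elementary regions are needed, and the scalar Cartan lemma suffices.

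Section 2 contains the facts on semi-algebraic sets. The inductive step is proved in Section 3, and the large deviation theorem and localization in Section 4. Section 5 treats the density of states and duality. Section 6 treats transport and the examples.

\section{Preparations}

\subsection{Notation}
We identify $\T$ with $[0,1)$ and reduce $x+nA$ modulo $1$ when testing membership in a set. Sections of sets are denoted by subscripts. We write $T=T(x)=H(x)-E$. Translation by $n$ conjugates $T(x)$ to $T(x+nA)$. The norm $\|\cdot\|$ is the $\ell^2$ norm, and
$$\|u\|_\gamma=\sum_n|u(n)|e^{\gamma|n|},\qquad 0\le\gamma\le\rho/2.$$
In particular $\|\cdot\|_0$ is the $\ell^1$ norm. In $B^C$ and $N^C$, the exponent $C$ depends only on $d$ and $k$ and may change from line to line. Until the end of Section \ref{sldt}, ``large'' means larger than a number depending only on $d,k,\rho$.

An integer $N$ is \emph{admissible} if $f$ extends holomorphically to $|\Im z|\le 1/N$ and is bounded there by $N$. If $N$ is admissible, so is every larger integer. For large admissible $N$, truncate the Fourier series of $f$ at order $N^3$, and then the Taylor series at order $N^6$. This gives a real polynomial $f_N$ of degree at most $N^6$ with
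\begin{equation}\label{approx}
|f(z)-f_N(z)|\le e^{-N^2}\qquad\text{for }|\Re z|\le N^2,\ |\Im z|\le 1/(2N).
\end{equation}

\subsection{The Christoffel function}
We have
\begin{equation}\label{min}
\kappa_N(x,E)=\min_{\operatorname{supp}g\subset\Lambda_N}\big(\|Tg-\delta_0\|^2+e^{-2N}\|g\|^2\big),
\end{equation}
since both sides equal $\langle\delta_0,(1+e^{2N}T\Pi_NT)^{-1}\delta_0\rangle$. Hence $\kappa_N\le1$, $\kappa_N$ is nonincreasing in $N$, and the minimizer satisfies $\|g\|\le e^N$. It follows that
\begin{equation}\label{lip}
\text{replacing $T$ by $T'$ changes $\sqrt{\kappa_N(x,E)}$ by at most }e^N\|T-T'\|.
\end{equation}
Multiplying $T$ by a nonzero constant changes $\kappa_N$ by a bounded factor. Energies outside the spectrum of the family are insulating, by the Combes--Thomas estimate. Finally, testing \eqref{kappa} with $\psi=1_{[E-e^{-N},E+e^{-N}]}(H(x))\delta_0$ gives
\begin{equation}\label{ids}
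\cN([E-e^{-N},E+e^{-N}])\le2\kappa_N(E).
\end{equation}

\subsection{Semi-algebraic sets}
A set has \emph{degree at most} $B\ge2$ if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. The degree of a function is that of its graph. The number of variables will always be bounded in terms of $d$ and $k$. We use three standard facts \cite[Chapters 5, 7, 14]{bpr}, in which the bounds do not depend on the coefficients.
\begin{itemize}
\item A set of degree at most $B$ has at most $B^C$ connected components.
\item A set defined by a first order formula of bounded length from sets of degree at most $B$ has degree at most $B^C$.
\item A semi-algebraic function is $C^1$ on an open subset of full measure in its domain.
\end{itemize}

We need three consequences. If $Z\subset[0,1]^m$ has degree at most $B$, then
\begin{equation}\label{erode}
\mes\{z\in Z:\ z+[-\delta,\delta]^m\not\subset Z\}\le B^C\delta .
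\end{equation}
Indeed, on a line the set has at most $B^C$ endpoints, and one can treat the coordinates one at a time. In particular $\mes Z\le B^C\delta$ if $Z$ contains no cube of side $\delta$ (cubes are always parallel to the axes). Next, if $\phi$ has degree at most $B$ and domain in $[0,1]^m$, then
\begin{equation}\label{bv}
\int_{\{|\phi|\le\eta\}}|\partial_i\phi|\le B^C\eta ,
\end{equation}
because on a line each level set has at most $B^C$ isolated points. Lastly, in a bounded family of degree at most $B$ one can select a point from each nonempty section by a map of degree at most $B^C$. To do so, choose the coordinates successively, each time as the midpoint of the leftmost component of the available values.

The next three lemmas are versions of results of Bourgain \cite{gafa,bbook}; Lemma \ref{steep} goes back to \cite{bg}. We prove them in the form we need.

\begin{lem}\label{elim}
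Let $J$ be a bounded interval and let $W\subset\R^a\times J\times[0,1]^m$ have degree at most $B$. Suppose that $\mes W_{u,t}\le\eta$ for all $u,t$. Then
$$W'=\{(u,y_1,y_2):\ y_1,y_2\in W_{u,t}\text{ for some }t\in J\}$$
has degree at most $B^C$, and $\mes W'_u\le B^C\eta$ for all $u$.
\end{lem}

\begin{proof}
Fix $u$ and let $J(y)=\{t:y\in W_{u,t}\}$. Suppose that $J(y_1)\cap J(y_2)\neq\emptyset$, and let $t_0$ be its infimum. Then $t_0$ is a boundary point of one of the two sets, say of $J(y_1)$. Moreover, $J(y_2)$ contains $t_0$ or an interval $(t_0,t_0+\varepsilon)$, so
$$y_2\in W_{u,t_0}\cup\liminf_{j\to\infty}W_{u,t_0+1/j}.$$
This set has measure at most $2\eta$. For each $y_1$ there are at most $B^C$ choices of $t_0$, and Fubini's theorem finishes the proof.
\end{proof}

\begin{lem}\label{steep}
Let $1\le j\le2^{k+3}$ and $0<\varepsilon,\delta<1$. Let $Z\subset[0,1]^{dk}\times[0,1]^{jk}$ have degree at most $B$ and measure at most $\varepsilon\delta^k$. Then there is $Z'\subset[0,1]^{dk}\times[0,1]^{(j-1)k}$, of degree at most $B^C$ and measure at most $B^C\varepsilon$, such that
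$$\mes\{A:\ (A,n_1A,\dots,n_jA)\in Z,\ (A,n_1A,\dots,n_{j-1}A)\notin Z'\}\le B^C\delta$$
whenever $n_1,\dots,n_j\in\Z^d$ satisfy $\max(1,|n_1|,\dots,|n_{j-1}|)\le\varepsilon|n_j|$.
\end{lem}

\begin{proof}
Write points of $Z$ as $(u,y)$, where $y$ consists of the last $k$ coordinates. Let $Z'$ be the set of $u$ for which there are $y$ and a matrix $M$ with entries in $[-1,1]$ such that
$$(u+\varepsilon Mt,\ y+t)\in Z\qquad\text{for all }t\in[0,\delta]^k.$$
Select $y(u)$ and $M(u)$ by maps of degree at most $B^C$. Let $U\subset Z'$ be the open set on which these maps are $C^1$ with all partial derivatives less than $c/\varepsilon$ in modulus. Here $c=c(d,k)$ is small. By \eqref{bv}, $\mes(Z'\setminus U)\le B^C\varepsilon$.

On $U\times(0,\delta)^k$ the map $(u,t)\mapsto(u+\varepsilon M(u)t,\,y(u)+t)$ has Jacobian
$$\det\big(1+\varepsilon\,\partial_u(Mt)-\varepsilon M\,\partial_uy\big)\ge1/2 .$$
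Its fibers there consist of isolated points of sets of degree at most $B^C$, so it is at most $B^C$-to-one. Its image lies in $Z$. Hence $\delta^k\mes U\le B^C\mes Z$, and $\mes Z'\le B^C\varepsilon$.

For any $u_0$ and any $M$ with entries in $[-1,1]$, the set
$$\{y:\ (u_0+\varepsilon My,y)\in Z,\ u_0+\varepsilon My\notin Z'\}$$
contains no cube of side $\delta$, by the definition of $Z'$. So its measure is at most $B^C\delta$.

Now choose a coordinate of $n_j$ of modulus $|n_j|$. Vary the corresponding row $\omega\in[0,1)^k$ of $A$ and fix the other rows. The cube $[0,1)^k$ splits into at most $C|n_j|^k$ boxes on which all the fractional parts $n_lA$ are affine in $\omega$. On each box we may use $y=n_jA$ as the variable, with Jacobian $|n_j|^k$. Then $(A,n_1A,\dots,n_{j-1}A)=u_0+\varepsilon My$ with $M$ as above. Each box thus contributes at most $|n_j|^{-k}B^C\delta$. Sum over the boxes and integrate over the other rows.
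\end{proof}

From now on $q=d+6$.

\begin{lem}\label{ann}
There is $b_0=b_0(d,k)$ such that the following holds for all large integers $B$. Let $\mathcal P\subset\R^3$ be a bounded box, and let $Y\subset[0,1]^{dk}\times\mathcal P\times[0,1]^k$ have degree at most $B$. Then there is $\Omega\subset\T^{d\times k}$, with complement of measure at most $B^{-3}$, such that if
$$A\in\Omega,\qquad p\in\mathcal P,\qquad \mes Y_{A,p}\le B^{-b_0},\qquad x\in\T^k,$$
then for some integer $R\ge B$ with $R^q\le B^{b_0}$,
$$x+nA\notin Y_{A,p}\qquad\text{for all }R<|n|\le R^q .$$
\end{lem}

\begin{proof}
Let $J=2^{k+3}$, and let $D=D(d,k)$ be a large integer. For $1\le j\le J$ put
$$R_j=B^{D^j},\qquad\varepsilon_j=R_j^{-1/2},\qquad\delta_j=R_j^{-Jdq-1}.$$
Let $\tau=R_J^{-D}$, and choose $b_0$ with $B^{-b_0}<\tau^k$ and $R_J^q\le B^{b_0}$. The exponents $C$ below do not depend on $D$, because $\tau,\varepsilon_j,\delta_j$ enter only as coefficients.

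Let $Y^*$ be obtained from $Y$ by deleting all sections $Y_{A,p}$ that contain a cube of side $\tau$. Sections of measure at most $B^{-b_0}$ are kept, and all sections of $Y^*$ have measure at most $B^C\tau$. Apply Lemma \ref{elim} $k+3$ times, eliminating the coordinates of $(p,x)$. It shows that
$$Z_J=\{(A,y_1,\dots,y_J):\ \text{for some $(p,x)$, }x+y_j\in Y^*_{A,p}\text{ for all }j\}$$
has degree at most $B^C$ and measure at most $B^C\tau\le\varepsilon_J\delta_J^k$.

Define $Z_{j-1}=Z_j'$ by Lemma \ref{steep} with parameters $\varepsilon_j,\delta_j$, for $j=J,\dots,1$. This is allowed, since for $j\ge2$ and large $D$
$$\mes Z_{j-1}\le B^CR_{j-1}^{-D/2}\le\varepsilon_{j-1}\delta_{j-1}^k .$$
Remove the set $Z_0$, of measure at most $B^{C-D/2}$. For each $j$ and all $n_1,\dots,n_j$ with $R_l<|n_l|\le R_l^q$, also remove the set of $A$ in Lemma \ref{steep}. That lemma applies if $D\ge2q$, and the measure removed at level $j$ is at most $(3R_j^q)^{dJ}B^C\delta_j\le B^CR_j^{-1}$. For large $D$ the total is at most $B^{-3}$. Let $\Omega$ be what remains.

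If the conclusion failed for $R=R_1,\dots,R_J$, there would be $n_l$ as above with $(A,n_1A,\dots,n_JA)\in Z_J$. For $A\in\Omega$, descending in $j$ would give $A\in Z_0$, a contradiction.
\end{proof}

\section{Approximate fundamental solutions and Cartan's Lemma}

\begin{defn}
Let $0<\gamma\le\rho/2$. A phase $x$ is \emph{$(\gamma,N)$-good} at $E$ if there is $g$ supported in $\Lambda_N$ with
$$\|g\|\le e^N,\qquad\|T(x)g-\delta_0\|_\gamma\le N^{-2d}.$$
It is \emph{$\gamma$-regular} at $E$ if $\|T(x)g-\delta_0\|_\gamma\le1/2$ for some finitely supported $g$.
\end{defn}

Regular phases obey a maximum principle.

\begin{lem}\label{max}
Suppose that $x+nA$ is $\gamma$-regular for all $n\in\Lambda\subset\Z^d$. If $T(x)\psi=0$ and $\psi$ grows subexponentially, then for all $n$
$$|\psi(n)|\le\sup_{m\notin\Lambda}e^{-\gamma|m-n|}|\psi(m)|,$$
where an empty supremum is $0$.
\end{lem}

\begin{proof}
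Let $l\in\Lambda$. Pairing $\psi$ with $\delta_l-T(x)g$, for the translated $g$, gives
$$|\psi(l)|\le\tfrac12\sup_me^{-\gamma|m-l|}|\psi(m)|.$$
By the triangle inequality, a positive maximum of $m\mapsto e^{-\gamma|m-n|}|\psi(m)|$ cannot be attained in $\Lambda$.
\end{proof}

The next lemma describes good phases semi-algebraically. Its last part provides the balls of polynomial radius.

\begin{lem}\label{stab}
Let $N$ be large and admissible, and let $0<\tau<1/N$. There are sets $X\subset Y$ of degree at most $N^C$ in the variables $(A,p,x)$, where
$$p=(\lambda,E,e^\gamma)\in[-N,N]^2\times[1,e^{\rho/2}],$$
with $X$ and $C$ independent of $\tau$, such that the following hold.
\begin{enumerate}
\item[(i)] Let $|E'-E|\le e^{-N^2}$. If $x$ is $(\gamma,N)$-good at $E'$, then $x\notin X_{A,p}$. If $x\notin X_{A,p}$, then $x$ is $\gamma$-regular at $E'$.
\item[(ii)] $\mes(Y_{A,p}\setminus X_{A,p})\le N^C\tau$.
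\item[(iii)] If $x\notin Y_{A,p}$, there is $g(z)$, supported in $\Lambda_N$ and holomorphic for $z\in\C^k$ with $|z|\le\tau/(4k)$, such that
$$\|g(z)\|_0\le e^{3N},\qquad\|T(x+z)g(z)-\delta_0\|_\gamma\le1/2.$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde T(x)=\Pi_{N^2}(S+\lambda f_N(x+nA)-E)\Pi_N$, a matrix of polynomials. Let $g$ be supported in $\Lambda_N$ with $\|g\|_0\le e^{3N}$, and let $|z|\le1/(2N)$. Then \eqref{hop} and \eqref{approx} give
\begin{equation}\label{err}
\|(H(x+z)-E')g-\tilde T(x+z)g\|_\gamma\le e^{-N}.
\end{equation}
Let $W$ be multiplication by $e^{\gamma|n|}$. For real $x$ let $\Phi$ be the minimum over $g\in\ell^2(\Lambda_N)$ of
$$\|W(\tilde Tg-\delta_0)\|^2+e^{-4N}\|g\|^2 .$$
The minimizer is $g=(\tilde T^*W^2\tilde T+e^{-4N})^{-1}\tilde T^*\delta_0$. Put
$$\xi=\delta_0-\tilde Tg,\qquad Q=\det(\tilde T^*W^2\tilde T+e^{-4N})>0 .$$
By Cramer's rule $Q$, $Qg(n)$ and $Q\xi(n)$ are polynomials in $(A,p,x)$ of degree at most $N^C$. So $X=\{\Phi>4N^{-4d}\}$ has degree at most $N^C$.

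By \eqref{err}, a good phase has $\Phi\le(N^{-2d}+e^{-N})^2+e^{-2N}\le4N^{-4d}$. Conversely, outside $X$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{real}
\|g\|_0\le\tfrac12e^{3N},\qquad\|\xi\|_\gamma\le(2N^2+1)^{d/2}\cdot2N^{-2d}\le\tfrac18 .
\end{equation}
With \eqref{err} this proves (i).

Let $\mathcal F$ consist of the polynomials $Q$, $Qg(n)$, $Q\xi(n)$ and all their partial derivatives in $x$. It has at most $N^C$ elements. Define
$$Y=X\cup\bigcup_{F\in\mathcal F}\bigcup_{i=1}^k\{|\partial_{x_i}F|>\tau^{-1}|F|\}.$$
For a nonzero polynomial $F$ of degree $D$ in one variable, $|F'|>\tau^{-1}|F|$ can hold only within distance $D\tau$ of a complex zero. The real points in question have measure at most $2D^2\tau$. For $F=0$ there are none. Fubini's theorem gives (ii).

If $x\notin Y_{A,p}$, then $|\partial^\nu F(x)|\le\tau^{-(\nu_1+\dots+\nu_k)}|F(x)|$ for all $F\in\mathcal F$ and all multi-indices $\nu$. By Taylor's formula,
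$$|F(x+z)-F(x)|\le(e^{1/4}-1)|F(x)|\le\tfrac13|F(x)|\qquad\text{for }|z|\le\tau/(4k).$$
So the rational functions $g(n)$ and $\xi(n)$ are holomorphic in this polydisc, and their moduli are at most twice their moduli at $x$. The identity $\xi=\delta_0-\tilde Tg$ persists. Now \eqref{real} and \eqref{err} give (iii).
\end{proof}

\begin{lem}[Cartan]\label{car}
Let $F$ be holomorphic for $z\in\C^k$, $|z|\le r$, with $|F|\le e^a$, where $a\ge1$. Suppose that $|F(z_0)|\ge e^{-a}$ at a point $z_0$ of the real cube $\mathcal Q=[-r/20,r/20]^k$. Then for $t>0$
$$\mes\{z\in\mathcal Q:\ |F(z)|<e^{-t}\}\le Ce^{-ct/a}\mes\mathcal Q,$$
where $C,c>0$ depend only on $k$.
\end{lem}

\begin{proof}
For $k=1$ this is Cartan's lower bound \cite[Lecture 11]{levin}. In general, apply that bound to $\zeta\mapsto F(z_0+\zeta\theta)$ for each real $\theta$ with $|\theta|=1$, and integrate in polar coordinates about $z_0$.
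\end{proof}

We can now prove the inductive step.

\begin{prop}\label{step}
There are integers $b,P_1\ge2$, depending only on $d$ and $k$, with the following property. For each large admissible $N$ there is $\Omega^N\subset\T^{d\times k}$ with complement of measure at most $N^{-3}$. Let
$$A\in\Omega^N,\qquad|\lambda|,|E|\le N,\qquad 1/(2N)\le\gamma\le\rho/2,$$
and suppose that the phases which are not $(\gamma,N)$-good have measure at most $N^{-P_1}$. Then for every $x$ outside a set of measure $e^{-N}$ there is $g$ supported in $\Lambda_{N^b}$ with
$$\|g\|\le e^{N^b/2},\qquad\|T(x)g-\delta_0\|_{\gamma-N^{-2}}\le e^{-N}.$$
\end{prop}

\begin{proof}
\emph{Choice of constants.} Let $C_0$ be an integer that serves as the exponent $C$ in Lemma \ref{stab}. Put
$$b_1=C_0b_0,\qquad\tau=N^{-b_1-C_0-1},\qquad r=\tau/(4k),\qquad b=b_1+1 .$$
Let $\Omega^N$ be given by Lemma \ref{ann} for the set $Y$, with $B=N^{C_0}$. Choose $P_1>b_1$ so that, for large $N$,
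\begin{equation}\label{P1}
(3N^{b_1})^dN^{-P_1}<(r/10)^k .
\end{equation}
By Lemma \ref{stab}(i) and (ii), $\mes Y_{A,p}\le N^{-P_1}+N^{C_0}\tau\le B^{-b_0}$.

Cover $\T^k$ by cubes $x_0+\mathcal Q$, with $\mathcal Q=[-r/20,r/20]^k$, of total measure at most $2$. Fix one of them and write $T=T(x_0+z)$. Lemma \ref{ann} gives $R\ge N$, with $L=R^q\le N^{b_1}$, such that $x_0+nA\notin Y_{A,p}$ for all $n$ in the annulus $\mathcal A=\Lambda_L\setminus\Lambda_R$.

\emph{The annulus.} For $n\in\mathcal A$, Lemma \ref{stab}(iii) provides $g_n(z)$, supported in $n+\Lambda_N$ and holomorphic for $|z|\le r$, such that
$$\|g_n\|_0\le e^{3N},\qquad\sum_l|\xi_n(l)|e^{\gamma|l-n|}\le\tfrac12,\qquad\text{where }\xi_n=\delta_n-Tg_n .$$
Define operators by $G\delta_n=g_n$ and $K\delta_n=\xi_n$ for $n\in\mathcal A$, and $G\delta_n=K\delta_n=0$ otherwise. Then $K$ has norm at most $1/2$ for both $\|\cdot\|_0$ and $\|\cdot\|_\gamma$, and $TG=1_{\mathcal A}-K$. Hence, for any $u\in\ell^1$,
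\begin{equation}\label{sweep}
u-TGv=\Pi_Rv+(1-\Pi_L)v,\qquad\text{where }v=(1-K)^{-1}u .
\end{equation}

\emph{The core.} Let $m=\#\Lambda_R\le(3R)^d$. By \eqref{P1} there is $z_0\in\mathcal Q$ such that $x_0+z_0+nA$ is $(\gamma,N)$-good for all $n\in\Lambda_R$. So there are $h_n$, supported in $n+\Lambda_N$, with
$$\|h_n\|_0\le e^{2N},\qquad\|T(x_0+z_0)h_n-\delta_n\|_0\le\tfrac14 .$$
Define $h\delta_n=h_n$ for $n\in\Lambda_R$. This operator does not depend on $z$. Consider the holomorphic $m\times m$ matrix
$$D(z)=\Pi_R(1-K(z))^{-1}T(x_0+z)h .$$
The operator $T$ has norm at most $2N^2$ for both $\|\cdot\|_0$ and $\|\cdot\|_\gamma$. So the columns of $D$ have $\ell^1$ norm at most $e^{3N}$, and all minors of $D$, including $\det D$, are bounded by $e^{3Nm}$.

Since $K\delta_n=0$ for $n\in\Lambda_R$, the matrix $D(z_0)-1$ has norm at most $1/2$ on $\ell^1$. Thus $|\det D(z_0)|\ge2^{-m}$. Apply Lemma \ref{car} with $a=3Nm$ and $t=N^3m$. It gives
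$$|\det D(z)|\ge e^{-N^3m}$$
for all $z\in\mathcal Q$ outside a set of relative measure $Ce^{-cN^2}\le\frac12e^{-N}$.

\emph{The new solution.} For such $z$ let $w=D(z)^{-1}\delta_0$. By Cramer's rule, $\|w\|_0\le e^{2N^3m}$. Put
$$u=Thw,\qquad v=(1-K)^{-1}u,\qquad g=hw-Gv .$$
Then $\|v\|_\gamma\le4N^2e^{\gamma(R+N)+2N}\|w\|_0\le e^{3N^3m}$ and $\|g\|_0\le e^{4N^3m}$. Also $g$ is supported in $\Lambda_{L+N}$. Since $\Pi_Rv=Dw=\delta_0$, identity \eqref{sweep} gives $Tg-\delta_0=(1-\Pi_L)v$. Therefore
$$\|Tg-\delta_0\|_{\gamma-N^{-2}}\le e^{-L/N^2+3N^3m}.$$
Finally, $N^3m\le3^dR^{d+3}$, while $L/N^2\ge R^{d+4}$. So the last bound is at most $e^{-N}$, and $\|g\|\le e^L\le e^{N^b/2}$.
\end{proof}

\section{Large deviation theorem and proof of localization}

\subsection{The large deviation theorem}\label{sldt}
For large admissible $N$ let $\Omega_N=\bigcap_{N'\ge N}\Omega^{N'}$. These sets depend only on $S$ and $f$. They increase with $N$, and $\mes(\T^{d\times k}\setminus\Omega_N)\le1/N$. Put $P=P_1+6d$ and $\sigma=1/(2b^2)$.

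\begin{thm}[LDT]\label{ldt}
Let $N$ be admissible and larger than a constant depending only on $d,k,\rho$. Suppose that $A\in\Omega_N$, $|\lambda|,|E|\le N$ and $\kappa_N(E)\le N^{-P}$. Then, with $\gamma=1/(2N)$, for all $L\ge N^b$
\begin{equation}\label{ld}
\mes\{x:\ x\text{ is not $(\gamma,L)$-good at }E\}\le e^{-L^\sigma},\qquad\kappa_L(E)\le e^{-L^\sigma}.
\end{equation}
\end{thm}

\begin{proof}
Outside a set of measure $N^{-P_1}$ we have $\kappa_N(x,E)\le N^{-6d}$. For such $x$, the minimizer $g$ in \eqref{min} satisfies $\|g\|\le e^N$, and $\xi=\delta_0-Tg$ satisfies $\|\xi\|\le N^{-3d}$. For $|n|>N$, \eqref{hop} gives $|\xi(n)|\le\rho^{-1}e^{2N-\rho(|n|-N)}$. Use the first bound on $\xi$ for $|n|\le20N/\rho$, and the second for the remaining $n$. This gives $\|\xi\|_{1/N}\le N^{-2d}$, so $x$ is $(1/N,N)$-good.

Put $N_j=N^{b^j}$ and $\gamma_j=1/N-\sum_{i<j}N_i^{-2}\ge1/(2N)$. We have just checked the hypothesis of Proposition \ref{step} for $(\gamma_j,N_j)$ with $j=0$. Suppose that it holds for some $j$, and let $N_{j+1}\le L\le N_{j+2}$. The proposition shows that, outside a set of measure $e^{-N_j}$, every phase is $(\gamma_{j+1},L)$-good and satisfies $\kappa_L(x,E)\le e^{-N_j}$. Since $e^{-N_j}\le N_{j+1}^{-P_1}$, the induction continues. Since $2e^{-N_j}\le e^{-L^\sigma}$, we obtain \eqref{ld}.
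\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Almost every $A$ belongs to $\Omega_{N_0}$ for some large admissible $N_0$. If (II) fails, Theorem \ref{ldt} gives (I). If (I) holds, choose $N>\max(N_0,|\lambda|,|E|)$ with $\kappa_N(E)<N^{-P}$. By \eqref{lip} this inequality persists for nearby $(\lambda,E)$, and Theorem \ref{ldt} applies to these as well.
\end{proof}

The same argument and compactness show, for these $A$, that
\begin{equation}\label{unif}
\begin{gathered}
\text{for each compact $I\subset\cI_\lambda$ there are $\gamma\in\{\tfrac12,\tfrac13,\dots\}$ and $L_0$}\\
\text{such that \eqref{ld} holds for all $E\in I$ and $L\ge L_0$.}
\end{gathered}
\end{equation}
With \eqref{ids} this proves \eqref{mod}.

\subsection{Elimination of the energy}
We follow the strategy of \cite{bg,gafa}. Fix $\lambda$. There are countably many $\gamma$ in \eqref{unif}, so we may fix $\gamma$ too, and consider pairs $(A,I)$ for which \eqref{unif} holds with this $\gamma$.

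Let $X_N(A,E)$ be the section of the set $X$ in Lemma \ref{stab}, and put $\tau_N=e^{-N^\sigma/(2k)}$. Let $X_N^*(A,E)=X_N(A,E)$ if this set contains no cube of side $\tau_N$, and $X_N^*(A,E)=\emptyset$ otherwise. The family $X_N^*$ has degree at most $N^C$, and all its sections have measure at most $N^C\tau_N$. Let $E\in I$, let $N$ be large and let $|E'-E|\le e^{-N^2}$. By Lemma \ref{stab}(i), $\mes X_N(A,E')\le e^{-N^\sigma}$, and so
\begin{equation}\label{reg}
\text{every phase outside $X_N^*(A,E')=X_N(A,E')$ is $\gamma$-regular at $E$.}
\end{equation}

We will use the following twice. Suppose that $Z_N\subset[0,1]^{dk}\times[0,1]^k$ has degree at most $N^C$ and measure $O(N^{-p})$ for every $p$. Then there is an integer $a$ such that, for almost every $A$ and all large $N$,
\begin{equation}\label{avoid}
(A,nA)\notin Z_N\qquad\text{for }N^a\le|n|\le N^{3a}.
\end{equation}
Indeed, Lemma \ref{steep} with $j=1$, $\varepsilon=N^{-a}$ and $\delta=N^{-(3d+1)a}$ bounds the measure of the exceptional $A$ by $N^{C-a}$. The Borel--Cantelli lemma applies for large $a$.

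\begin{proof}[\bf Proof of Theorem \ref{loc}(a)]
Fix $x$. By Schnol's theorem \cite{han}, it suffices to consider $E\in I$ and a nonzero solution of $T(x)\psi=0$ with $|\psi(n)|\le(1+|n|)^d$, and to show that $\psi$ decays exponentially.

Apply Lemma \ref{ann} to $X$ at each scale $N$, and use the Borel--Cantelli lemma and \eqref{reg}. For almost every $A$ and all large $N$ we obtain $R\ge N$, with $L=R^q\le N^{b_1}$, such that $x+nA$ is $\gamma$-regular at $E$ for $R<|n|\le L$. By Lemma \ref{max},
$$|\psi(n)|\le e^{-\gamma L/6}\qquad\text{for }L/4\le|n|\le3L/4 .$$
With $\ell=\lfloor L/2\rfloor$, this and \eqref{hop} give $\|\Pi_\ell T\Pi_\ell\psi\|\le e^{-\gamma L/7}$. Also $\|\Pi_\ell\psi\|$ is bounded below as $N\to\infty$. So $E$ is within $e^{-N^2}$ of an eigenvalue $E'$ of the matrix
\begin{equation}\label{mat}
\Pi_\ell\big(S+\lambda f_{N^{b_1}}(x+nA)\big)\Pi_\ell .
\end{equation}
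Let $Z_N$ be the set of $(A,y)$ such that $x+y\in X_N^*(A,E')$ for some $\ell\le N^{b_1}$ and some eigenvalue $E'\in[-N,N]$ of \eqref{mat}. It does not depend on $E$ or $\psi$. It has degree at most $N^C$ and measure at most $N^C\tau_N$.

By \eqref{avoid} and \eqref{reg}, for almost every $A$ the phase $x+nA$ is $\gamma$-regular at $E$ for $N^a\le|n|\le N^{3a}$ and all large $N$. This covers all $n$ outside a finite set. Lemma \ref{max} now gives $|\psi(n)|\le C_\psi e^{-\gamma|n|}$.
\end{proof}

The exceptional sets in this proof are jointly measurable in $(x,A)$. So for almost every $A$, Anderson localization in $\cI_\lambda$ holds for almost every $x$.

\begin{proof}[\bf Proof of \eqref{dl}]
Let
$$\mathcal D_N=\{(A,y,x):\ x\in X_N^*(A,E)\text{ and }x+y\in X_N^*(A,E)\text{ for some }E\}.$$
By Lemma \ref{elim}, $\mes\mathcal D_N\le N^C\tau_N$. Let $Z_N$ be the set of $(A,y)$ for which $(\mathcal D_N)_{A,y}$ contains a cube of side $\tau_N^{1/(2k)}$. Then $\mes Z_N\le N^C\tau_N^{1/2}$. By \eqref{avoid} and \eqref{erode}, for almost every $A$ and all large $N$,
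$$\mes(\mathcal D_N)_{A,nA}\le N^C\tau_N^{1/(2k)}\qquad\text{for }N^a\le|n|\le N^{3a}.$$

Given a large $n$, choose $N$ with $N^{2a}\le|n|<(N+1)^{2a}$. Apply the last bound to every pair of sites, one in $\Lambda_{N^a}$ and one in $n+\Lambda_{N^a}$. By \eqref{reg}, the following holds for $x$ outside a set of measure $N^C\tau_N^{1/(2k)}$. For every $E\in I$, in at least one of the two cubes all the phases $x+mA$ are $\gamma$-regular at $E$.

Let $\{\psi_j\}$ be an orthonormal basis of eigenfunctions for the spectral subspace of $I$. By Lemma \ref{max}, for each $j$ we have
$$|\psi_j(l)|\le\sum_{|m|>N^a}e^{-\gamma|m|}|\psi_j(l+m)|\qquad\text{for }l=0\text{ or for }l=n .$$
Since $\sum_j|\psi_j(l)||\psi_j(l')|\le1$ for all $l,l'$, it follows that
$$\sum_j|\psi_j(0)||\psi_j(n)|\le2\sum_{|m|>N^a}e^{-\gamma|m|}.$$
The left side bounds the integrand in \eqref{dl}. On the exceptional set that integrand is at most $1$. This proves \eqref{dl}.
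\end{proof}

\section{Density of states and duality}

\begin{proof}[\bf Proof that $\cN$ is absolutely continuous on $I$]
Fix $A$ for which \eqref{unif} holds and almost every $H(x)$ has Anderson localization in $I$. Let $\phi$ belong to a countable dense set of finitely supported unit vectors, and let $m$ be a positive integer. Let $F$ be the set of $x$ for which $H(x)$ has an eigenvalue $E(x)\in I$ with a normalized eigenfunction $\psi$ satisfying
$$|\psi(n)|\le me^{-|n|/m},\qquad|\langle\phi,\psi\rangle|^2\ge0.9 .$$
The value $E(x)$ is unique. By compactness, $F$ is closed and $E(\cdot)$ is continuous on it. These countably many functions account for all eigenvalues in $I$, for almost every $x$. So it suffices to show that $\{x\in F:E(x)\in Z\}$ is null for every Lebesgue null Borel set $Z$.

Put $\eta_N=e^{-\sqrt N}$ and $H_N(x)=\Pi_N(S+\lambda f_N(x+nA))\Pi_N$. Let $E_N(x)$ be the least $t\in I$ with
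\begin{equation}\label{pois}
\eta_N^2\big\langle\phi,\big((H_N(x)-t)^2+\eta_N^2\big)^{-1}\phi\big\rangle\ge\tfrac12,
\end{equation}
or $0$ if there is no such $t$. This function has degree at most $N^C$. Let $x\in F$ and let $N$ be large. Then $\|(H_N-E(x))\Pi_N\psi\|\le e^{-cN}$. So the spectral measure of $\phi$ for $H_N(x)$ has mass at least $0.8$ within distance $\eta_N/10$ of $E(x)$. Hence \eqref{pois} holds at $t=E(x)$ and fails when $|t-E(x)|\ge3\eta_N$. Thus
\begin{equation}\label{close}
|E_N-E|\le3\eta_N\quad\text{on }F.
\end{equation}
Applying \eqref{bv} to $E_N-E_{N+1}$, we find that $|\nabla E_N-\nabla E_{N+1}|\le\eta_N^{1/2}$ on $F$ outside a set of measure $N^C\eta_N^{1/2}$. So for almost every $x\in F$ there is $w(x)\in\R^k$ with
$$|\nabla E_N(x)-w(x)|\le\eta_N^{1/3}\qquad\text{for all large }N.$$

We claim that $w\ne0$ almost everywhere on $F$. Let $W_N$ be the set where $E_N$ is differentiable and $|\nabla E_N|\le\eta_N^{1/3}$. By \eqref{erode}, up to measure $1/N$ it is covered by at most $N^C$ grid cubes contained in $W_N$. On the part of $F$ in one such cube, $E(x)$ stays in an interval $J$ of length $\eta_N^{1/4}$ centered in $I$. This part has measure at most
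$$\tfrac{10}9\int\langle\phi,1_J(H(x))\phi\rangle\,dx\le C_\phi\,\cN(J).$$
By \eqref{ids} and \eqref{unif}, this is $O(N^{-p})$ for every $p$, uniformly over the cubes. So $\mes(F\cap W_N)\to0$, which proves the claim.

Suppose now that $E(x)\in Z$ on a subset of $F$ of positive measure. Passing to a smaller subset of positive measure, we may assume that $w_i>\tau$ on it for some $i$ and $\tau>0$; the case $w_i<-\tau$ is the same. Apply \eqref{erode} to the set where $E_N$ is differentiable and $\partial_iE_N\ge\tau$, and use the Borel--Cantelli lemma. We obtain $C_1$, $N_1$ and a further subset $F_1$ of positive measure such that, for all $x\in F_1$ and $N\ge N_1$,
$$\partial_iE_N\ge\tau\quad\text{on }x+[-N^{-C_1},N^{-C_1}]^k .$$
Let $x,x'\in F_1$ be close and differ only in the $i$th coordinate. Take the largest $N$ with $|x-x'|\le N^{-C_1}$. By \eqref{close},
$$|E(x)-E(x')|\ge\tau|x-x'|-6\eta_N\ge\tfrac\tau2|x-x'| .$$
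So on each line in the $i$th direction, $F_1$ is locally a Lipschitz image of a subset of $Z$. By Fubini's theorem $F_1$ is null, a contradiction.
\end{proof}

This completes the proof of Theorem \ref{loc}(b). The next proof uses Aubry duality in the spirit of \cite{gjls,bj}.

\begin{proof}[\bf Proof of Theorem \ref{tri}]
(a) For $u\in\ell^1(\Z^k)$ put
$$(\mathcal Bu)(n)=e^{2\pi in\cdot\theta}\sum_mu(m)e^{2\pi im\cdot(x+nA)} .$$
Direct substitution gives $H(x)\mathcal Bu=\mathcal B\,\lambda\hat H(\theta)u$. Also $\int\mathcal B\delta_0\,d\theta=\delta_0$. Hence, for every polynomial $\varphi$,
$$\int\varphi\,d\mu_x=\sum_me^{2\pi im\cdot x}\int\varphi\,d\nu_m,\qquad\text{where }\nu_m(J)=\int_{\T^d}\langle\delta_m,1_J(\lambda\hat H(\theta))\delta_0\rangle\,d\theta .$$
By approximation, for every continuous $\varphi$ the continuous function $x\mapsto\int\varphi\,d\mu_x$ has Fourier coefficients $\int\varphi\,d\nu_m$.

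Let $I$ be a compact interval of metallic energies, and apply Theorem \ref{loc}(b) to $\hat H$. By \eqref{dl}, $\sum_m|\nu_m|(I)<\infty$. So in the interior of $I$ we have $\mu_x=\sum_me^{2\pi im\cdot x}\nu_m$ for every $x$, with convergence in total variation. By the Cauchy--Schwarz inequality and covariance, $|\nu_m|\le\nu_0$. The measure $\nu_0$ is the rescaled density of states of $\hat H$, so it is absolutely continuous on $I$. Hence so is $\mu_x$ in the interior of $I$. The spectral measure of $\delta_n$ is $\mu_{x+nA}$, and (a) follows.

(b) Openness and the lower bounds follow from Theorem \ref{main} for $H$ and $\hat H$. For almost every $A$ the spectrum does not depend on $x$, and it depends continuously on $\lambda$. If a point of the spectrum were in both open sets, there would be such a point with $\lambda$ rational. Near that energy the spectrum would be both pure point and absolutely continuous for almost every $x$, which is impossible.

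Let $f$ and $s$ be nonconstant. By the large coupling statement in Section \ref{sex}, applied to $H$ and to $\hat H$, for almost every $A$ there is a coupling at which all energies are insulating, and one at which all are metallic. The graph of the top of the spectrum between these couplings is connected. So it contains a critical pair.
\end{proof}

\section{Transport, Green's functions and examples}

\subsection{Transport}
Let $g_\eta=(H(x)-E-i\eta)^{-1}\delta_0$, with $e^{-N}\le\eta\le1$. We have $T\Pi_Ng_\eta-\delta_0=i\eta g_\eta-T(1-\Pi_N)g_\eta$. So \eqref{min} gives
$$\kappa_N(x,E)\le3\eta^2\|g_\eta\|^2+C\|(1-\Pi_N)g_\eta\|^2 .$$
Let $\chi\in C_c^\infty$ equal $1$ near $E$. The functions $(1-\chi(t))/(t-E-i\eta)$ have all derivatives bounded uniformly in $\eta$, and locally uniformly in $E$. The Fourier transform and the ballistic bound $\||X|^pe^{-itH}\delta_0\|\le C_p(1+|t|)^p$ show that $(1-\chi(H))g_\eta$ decays faster than any power, with the same uniformity. Hence, for every $p$,
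\begin{equation}\label{key}
\kappa_N(E)\le3\int\frac{\eta^2\,d\cN(t)}{(t-E)^2+\eta^2}+C\int\|(1-\Pi_N)\chi(H)g_\eta\|^2dx+C_pN^{-p}.
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{loc}(c)]
We may assume that $\sigma'\le1$. Take $\chi$ supported in $I$ with $|\chi|\le1$, and $\eta=e^{-N^{\sigma'/2}}$. The first integral in \eqref{key} is at most $\cN([E-\sqrt\eta,E+\sqrt\eta])+\eta$. The second is at most $C\eta^{-2}\sum_{|n|>N}e^{-|n|^{\sigma'}}$. Both decay faster than any power of $N$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{trans}]
Let $\beta'>\beta$ and $N=\lceil\eta^{-\beta'}\rceil$, with $\eta$ small. Write
$$g_\eta=i\int_0^\infty e^{-it(H-E)-\eta t}\delta_0\,dt .$$
By \eqref{slow} and Minkowski's inequality, the second integral in \eqref{key} is at most $C_p(N^{-p}\eta^{-1-\beta p})^2$. This is smaller than any given power of $\eta$ when $p$ is large. By (II), every $E\in I\setminus\cI_\lambda$ therefore satisfies
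$$\int\frac{\eta^2\,d\cN(t)}{(t-E)^2+\eta^2}\ge c\,\eta^{P\beta'},$$
with $c$ independent of $E$. The sum of the left sides over any $\eta$-separated set of energies is bounded by an absolute constant. So such a subset of $I\setminus\cI_\lambda$ has $O(\eta^{-P\beta'})$ points. Let $\beta'\downarrow\beta$.
\end{proof}

\subsection{Exact solutions and Green's functions}\label{sgreen}
Let $S=\Delta$, and put
$$\kappa_N^0(x,E)=\sup\Big\{\frac{|\psi(0)|^2}{\|\psi\|^2}:\ \psi\neq0,\ T\psi=0\text{ on }\Lambda_N\Big\}=\min_{\operatorname{supp}g\subset\Lambda_N}\|Tg-\delta_0\|^2 .$$
If $g$ is supported in $\Lambda_N$, it can be recovered from $Tg$ layer by layer in the first coordinate. This gives $\|g\|\le e^{C_2N}\|Tg\|$ for an integer $C_2=C_2(d,\lambda,f,E)$. The minimizer has $\|Tg\|\le1$, and so
\begin{equation}\label{exact}
\kappa_{(C_2+1)N}(x,E)-e^{-2N}\le\kappa_N^0(x,E)\le\kappa_N(x,E).
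\end{equation}
Thus $\kappa_N^0$ defines the same insulating energies as $\kappa_N$.

\begin{prop}\label{green}
Let $S=\Delta$ and let $A$ be as in Theorem \ref{main}. If $E$ is insulating, there is $\gamma>0$ such that, for almost every $x$, the equation $T(x)g=\delta_0$ has a solution with $\|g\|_{\gamma}<\infty$. Otherwise there is $c>0$ such that, for all large $N$,
$$\liminf_{\eta\downarrow0}\int_{\T^k}\min\Big(1,\sum_{N\le|n|\le N+1}|(H(x)-E-i\eta)^{-1}(n,0)|^2\Big)dx\ge cN^{-P}.$$
\end{prop}

\begin{proof}
Let $E$ be insulating. By \eqref{ld}, for almost every $x$ there is $t$ such that each $x+nA$ is $(\gamma,\lceil t+|n|^{1/2}\rceil)$-good. Define $G$ and $K$ as in the proof of Proposition \ref{step}, with $\mathcal A=\Z^d$. Then $g=G(1-K)^{-1}\delta_0$ solves $Tg=\delta_0$, and $\|g\|_{\gamma/2}\le Ce^{3t}$.

For the second statement, use $T\Pi_Ng_\eta-\delta_0=i\eta\Pi_Ng_\eta+[\Delta,\Pi_N]g_\eta$. As $\eta\downarrow 0$, $\int\eta^2\|g_\eta\|^2dx$ tends to $\cN(\{E\})$, which is zero \cite{ds}. Now apply (II) and \eqref{exact}.
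\end{proof}

\subsection{One dimension and stability}\label{sex}

\begin{proof}[\bf Proof of Theorem \ref{ex}]
(a) Let $A$ be Diophantine and let the Lyapunov exponent be positive. We use the one-dimensional large deviation theorem \cite{bg,bbook}, in the form given in \cite[Section 3.1]{liu}. There is $c>0$ such that, outside a set of phases of measure $e^{-N^c}$, the inverse of $\Pi_NT\Pi_N$ has norm at most $e^{N^{1-c}}$, and its entries $(\pm N,0)$ are at most $e^{-cN}$ in modulus. Using its central column as $g$ in \eqref{min}, we see that $E$ is insulating.

Conversely, let $E$ be insulating. By \eqref{ld}, for almost every $x$ all the phases $x+nA$ are $\gamma$-regular. By Lemma \ref{max} there is no nonzero solution of subexponential growth. So the Lyapunov exponent cannot vanish.

(b) By \eqref{unif} we can choose a large admissible $N\ge2/\delta$, with $|\lambda|\le N$ and $I\subset[-N,N]$, such that $\sup_I\kappa_N\le\frac14N^{-P}$ for all $A$ with $I\subset\cI_\lambda(A)$, except on a set of measure $\delta/2$. Take $\varepsilon=\frac12e^{-N}N^{-P/2}$. By \eqref{lip}, the operator with $S'$ then has $\sup_I\kappa_N\le N^{-P}$. Apply Theorem \ref{ldt} to $S'$, which removes a further set of measure at most $1/N$.
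\end{proof}

\emph{Large coupling.} Let $f$ be nonconstant. For $S=0$ and $\lambda=1$,
$$\kappa_N(x,E)=\big(1+e^{2N}(f(x)-E)^2\big)^{-1}.$$
By the \L ojasiewicz inequality, every energy is insulating for every $A$. Apply Theorem \ref{ex}(b) with $S'=\lambda^{-1}S$ and an interval $I$ containing the range of $f$ in its interior, and rescale. For $\lambda\ge\lambda_0(\delta)$, all energies of \eqref{op} are insulating outside a set of $A$ of measure $\delta$.

\emph{Weakly coupled chains.} Let $\Delta_1$ be the Laplacian in the first coordinate of $\Z^d$. By \eqref{min}, $\kappa_N$ for $S=\Delta_1$ is at most $\kappa_N$ for a single chain, whose frequency is the first row of $A$. Consider those $A$ for which this chain has positive Lyapunov exponent on a compact interval $I$. By Theorem \ref{ex}, if $\varepsilon$ is small, then $I$ is insulating for $S=\Delta_1+\varepsilon(\Delta-\Delta_1)$ for all such $A$ outside a set of measure $\delta$.

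\subsection{Comparison with the Anderson model}

\begin{proof}[\bf Proof of Theorem \ref{and}]
Let $\Gamma$ be the covariance of $f$. Its Fourier coefficients are comparable to $M^{-k}e^{-\pi^2|m|_2^2/M^2}$. Hence
$$\mathbb E\sum_m|\hat f(m)|e^{2\pi|m|_1/M}\le CM^{k/2},\qquad1-\Gamma(y)\ge cM^{-k}\|y\|_\T^2,$$
where $\|\cdot\|_\T$ is the distance to $\Z^k$. Put $N'=M^{k+1}$. With probability tending to $1$, $N'$ is admissible and the spectrum lies in $[-N',N']$. The threshold for $N'$ in Theorem \ref{ldt} does not depend on $f$. So it suffices to show that, with probability tending to $1$,
\begin{equation}\label{goal}
\sup_{E\in I'}\kappa_{N'}(E)\le(N')^{-P},\qquad I'=I\cap[-N',N'] .
\end{equation}

Let $N=\lfloor M^{1/(2d+1)}\rfloor$ and $\eta=e^{-\sqrt N}$. Outside a set of $A$ of measure $CN^{-d}$ we have $\|nA\|_\T\ge N^{-2d}$ for $0<|n|\le4N$. Fix such an $A$. Note that
\begin{equation}\label{far}
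0\le\Gamma(y)\le Ce^{-N^2/4}\qquad\text{for }\|y\|_\T\ge\tfrac12N^{-2d}.
\end{equation}
Let $\Sigma(x)$ be the spectrum of $H(x)$ restricted to $\Lambda_N$, and let $G_E$ be the resolvent of this restriction.

\emph{Off-diagonal decay.} For fixed $x$, \eqref{far} shows that the law of $(f(x+nA))_{n\in\Lambda_N}$ is within $e^{-N}$ of that of $V$ in total variation. By \eqref{fm} there is $c'>0$ such that, with probability at least $1-e^{-c'N}$,
$$\int_{I'}\sum_{|n|=N}|G_E(0,n)|^\alpha\,dE\le e^{-c'N}.$$
On this event, let $E\in I'$ satisfy $\operatorname{dist}(E,\Sigma(x))\ge\eta$. Then $|G_E(0,n)|\le\eta$ for all $|n|=N$. Otherwise the resolvent identity would give $|G_{E'}(0,n)|\ge\eta/2$ for $|E'-E|\le\eta^3/4$, and the integral would be too large. Taking $g=G_E\delta_0$ in \eqref{min}, we get $\kappa_N(x,E)\le\eta$.

\emph{Distance to the spectrum.} We have
\begin{equation}\label{two}
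\sup_E\big(\mes\{x:\operatorname{dist}(E,\Sigma(x))<\eta\}\big)^2\le\mes\{(x,x'):\operatorname{dist}(\Sigma(x),\Sigma(x'))<2\eta\}.
\end{equation}
Discard the pairs with $\|x-x'+nA\|_\T<\eta^{1/2}$ for some $|n|\le2N$. They have measure at most $N^C\eta^{1/2}$. For any other pair, consider the points $x+nA$ and $x'+nA$ with $n\in\Lambda_N$. Each has at most one other such point at distance less than $\frac12N^{-2d}$. By \eqref{far}, the covariance matrix of the values of $f$ at these points is block diagonal with blocks of size at most $2$, up to an error $N^Ce^{-N^2/4}$. Its least eigenvalue is therefore at least $N^{-C}\eta$.

So this Gaussian vector is the sum of two independent ones, the first of which adds a common shift, of standard deviation at least $N^{-C}\eta^{1/2}$, to all the values $f(x+nA)$ and leaves the values $f(x'+nA)$ unchanged. Conditionally on the second, the first translates $\Sigma(x)$ and fixes $\Sigma(x')$. Hence the right side of \eqref{two} has expectation at most $N^C\eta^{1/2}$ for large $M$.

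Together the two estimates give $\mathbb E\sup_{I'}\kappa_N\le\eta^{1/5}$ for large $M$. Since $\kappa_{N'}\le\kappa_N$ and $N'\le N^C$, Markov's inequality proves \eqref{goal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{am} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993).

\bibitem{asfh} M. Aizenman, J. Schenker, R. Friedrich and D. Hundertmark, Finite-volume fractional-moment criteria for Anderson localization, Comm. Math. Phys. 224 (2001).

\bibitem{avila} A. Avila, Global theory of one-frequency Schr\"odinger operators, Acta Math. 215 (2015).

\bibitem{bpr} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{bbook} J. Bourgain, \emph{Green's function estimates for lattice Schr\"odinger operators and applications}, Ann. of Math. Studies 158, Princeton, 2005.

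\bibitem{gafa} J. Bourgain, Anderson localization for quasi-periodic lattice Schr\"odinger operators on $\Z^d$, $d$ arbitrary, Geom. Funct. Anal. 17 (2007).

\bibitem{bg} J. Bourgain and M. Goldstein, On nonperturbative localization with quasi-periodic potential, Ann. of Math. 152 (2000).

\bibitem{bgs} J. Bourgain, M. Goldstein and W. Schlag, Anderson localization for Schr\"odinger operators on $\Z^2$ with quasi-periodic potential, Acta Math. 188 (2002).

\bibitem{bj} J. Bourgain and S. Jitomirskaya, Absolutely continuous spectrum for 1D quasiperiodic operators, Invent. Math. 148 (2002).

\bibitem{csz} H. Cao, Y. Shi and Z. Zhang, Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators, arXiv:2603.07180.

\bibitem{cd} V. Chulaevsky and E. Dinaburg, Methods of KAM-theory for long-range quasi-periodic operators on $\Z^\nu$. Pure point spectrum, Comm. Math. Phys. 153 (1993).

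\bibitem{cs} V. Chulaevsky and S. Sodin, Anderson localisation in stationary ensembles of quasiperiodic operators, arXiv:1906.05752.

\bibitem{ds} F. Delyon and B. Souillard, Remark on the continuity of the density of states of ergodic finite difference operators, Comm. Math. Phys. 94 (1984).

\bibitem{gj} L. Ge and S. Jitomirskaya, Supercritical Anderson localization for Diophantine frequencies, arXiv:2612.25132.

\bibitem{gk} F. Germinet and A. Klein, A characterization of the Anderson metal-insulator transport transition, Duke Math. J. 124 (2004).

\bibitem{gjls} A. Gordon, S. Jitomirskaya, Y. Last and B. Simon, Duality and singular continuous spectrum in the almost Mathieu equation, Acta Math. 178 (1997).

\bibitem{han} R. Han, Shnol's theorem and the spectrum of long range operators, Proc. Amer. Math. Soc. 147 (2019).

\bibitem{j} S. Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, Ann. of Math. 150 (1999).

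\bibitem{jls} S. Jitomirskaya, W. Liu and Y. Shi, Anderson localization for multi-frequency quasi-periodic operators on $\Z^d$, Geom. Funct. Anal. 30 (2020); arXiv:1908.03805.

\bibitem{kps} Yu. Karpeshina, L. Parnovski and R. Shterenberg, Bethe--Sommerfeld conjecture and absolutely continuous spectrum of multi-dimensional quasi-periodic Schr\"odinger operators, arXiv:2010.05881.

\bibitem{kr} H. Kr\"uger, Absolutely continuous spectrum for quasi-periodic Schr\"odinger operators, arXiv:1306.4395.

\bibitem{levin} B. Ya. Levin, \emph{Lectures on entire functions}, Amer. Math. Soc., 1996.

\bibitem{liu} W. Liu, Quantitative inductive estimates for Green's functions of non-self-adjoint matrices, Anal. PDE 15 (2022); arXiv:2007.00578.

\bibitem{wxyz} J. Wang, X. Xu, J. You and Q. Zhou, Absolute continuity of the integrated density of states in the localized regime, arXiv:2305.00457.

\end{thebibliography}

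\end{document}
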